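\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\textsc{opt}}
\newcommand{\ALG}{\textsc{alg}}
\newcommand{\GR}{\textsc{greedy}}

\title{Near-Optimal Online Algorithms with Constant Advice for\\ the $k$-Server Problem and Scheduling Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how close to optimal an online algorithm can be when it receives a constant number of advice bits with each request. For the $k$-server problem, we give a deterministic $(1+\eps)$-competitive algorithm that uses $\log\frac1\eps+O(1)$ bits per request, for every $k$ and every metric space. We prove that $\log\frac1\eps-O(1)$ bits are necessary. Thus, once $b$ exceeds an absolute constant, the best competitive ratio with $b$ bits per request is $1+\Theta(2^{-b})$. The best bound in the literature was $\lceil\lceil\log k\rceil/(b-2)\rceil$.

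The same method gives, with $O(\log\frac1\eps)$ bits per request, a ratio of $2+\eps$ for makespan on $m$ unrelated machines, where any ratio below $2$ needs $\log m$ bits, and a $(1-\eps)$-approximate bipartite matching, which meets the known lower bound. Finally, on identical machines, we show that $\Theta(\log\frac1\eps)$ bits per request are necessary and sufficient for a ratio of $1+\eps$ for makespan, machine covering and the $\ell_p$ norm.
\end{abstract}

\section{Introduction}

An online algorithm has to answer each request before it sees the next one. Competitive analysis compares its cost with that of an offline optimum, and so measures the value of knowing the whole future. The framework of \emph{online computation with advice}~\cite{EFKR11,BKKKM09} measures the value of knowing a little of it. In the model of Emek et al.~\cite{EFKR11}, each request comes with $b$ bits written by an oracle that sees the entire input, and one asks how the competitive ratio depends on $b$.

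Renault, Ros\'en and van Stee~\cite{RRvS15} showed that, for bin packing and for scheduling on identical machines, $O(\frac1\eps\log\frac1\eps)$ bits per request give a ratio of $1+\eps$. The number of bits does not depend on the size of the instance. No such result is possible for metrical task systems~\cite{EFKR11}. They asked which other problems behave in this way, and what the correct trade-off between advice and competitive ratio is.

Their algorithms round the items to a constant number of types and use the fact that the bins or machines are interchangeable. The $k$-server problem, which has been a central example in the advice model from its start, has neither feature. Every server is in a different place, and the known algorithms for general metric spaces need $\Omega(\log k)$ bits per request even for a constant ratio. In this paper, we answer both questions for the $k$-server problem. We also treat unrelated machines and bipartite matching, and we determine the trade-off for the scheduling problems of~\cite{RRvS15}.

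\subsection{Related Work.}

Without advice, the deterministic competitive ratio of the $k$-server problem is at least $k$~\cite{MMS90}, and a matching upper bound was recently given by Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26}. The randomized ratio is $\Omega(\log^2k)$ on some metric spaces~\cite{BCR23}, and a recent preprint gives a matching upper bound~\cite{OAI26}.

With $b$ bits of advice per request, Emek et al.~\cite{EFKR11} obtained a ratio of $k^{O(1/b)}$. B\"ockenhauer et al.~\cite{BKKK11} improved this to $O(\log k/b)$, and Renault and Ros\'en~\cite{RR15} to $\lceil\lceil\log k\rceil/(b-2)\rceil$ for $3\le b\le\log k$. More is known for special spaces. In the Euclidean plane, a constant number of bits per request gives a constant ratio~\cite{BKKK11}. On $N$-point trees, $O(\log\log N)$ bits per request give an optimal solution~\cite{RR15}. On $N$-point planar graphs, $O(\log\log N)$ bits give a ratio of $3$~\cite{GKL13}. In general, optimality needs $\Omega(\log k)$ bits per request~\cite{BKKK11}.

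For makespan on $m$ unrelated machines, the competitive ratio without advice is $\Theta(\log m)$~\cite{ANR95,AAFPW97}. One predicted number per machine gives ratios that grow much more slowly with $m$~\cite{LLMV20,LX21}. For makespan on identical machines, the total amount of advice needed when it can all be read in advance is studied in~\cite{AH17,Doh15}.

For bipartite matching on $n$ vertices, D\"urr, Konrad and Renault~\cite{DKR16} showed that a $(1-\eps)$-approximation needs $\Omega(n\log\frac1\eps)$ bits in total and that $O(n/\eps^5)$ bits suffice. Chowdhury~\cite{Cho26} obtained sharp bounds when the neighbourhoods shrink over time, and lists the gap for general graphs as open.

\subsection{Our Results.}

Our main result is a deterministic $k$-server algorithm that is $(1+\eps)$-competitive on every metric space with $\log\frac1\eps+O(1)$ bits of advice per request (Theorem~\ref{thm:server}). The hidden constant is absolute. The space may be infinite and unbounded. We complement this with a lower bound of $\log\frac1\eps-8$ bits per request (Theorem~\ref{thm:serverlb}). Together they give the following.

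\begin{corollary}\label{cor:main}
There is an absolute constant $b_0$ such that, for all $b\ge b_0$, the best competitive ratio for the $k$-server problem with $b$ bits of advice per request, in the worst case over $k$ and the metric space, is $1+\Theta(2^{-b})$.
\end{corollary}

For makespan on unrelated machines, $O(\log\frac1\eps)$ bits per request give a ratio of $2+\eps$ (Theorem~\ref{thm:unrelated}). For any ratio below $2$, one cannot do better than to name the machine (Theorem~\ref{thm:schedlb}). For bipartite matching, $O(\log\frac1\eps)$ bits per request give a $(1-\eps)$-approximation (Theorem~\ref{thm:matching}), which closes the gap of~\cite{DKR16}. For identical machines, we reduce the advice of~\cite{RRvS15} to $O(\log\frac1\eps)$ bits per request and show that this is tight (Theorems~\ref{thm:identical} and~\ref{thm:schedlb}).

\subsection{Our Techniques.}

The advice does not describe the optimal solution. It describes \emph{prices} under which a greedy rule finds a different solution that is almost as good. Our $k$-server algorithm serves each request by the server that minimizes distance plus price, with distances rounded to an $\eps$ fraction of the average length of a move. Three observations make this work.

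First, there are \emph{integer} prices under which the greedy rule uses exactly the same set of departure points as the optimum (Lemma~\ref{lem:prices}). So the input can be cut into windows, and no error carries over from one window to the next. Second, these prices obey a Lipschitz condition. To compare the servers near a request, it is then enough to know their prices modulo a small number. Third, long moves, which need a larger modulus, are rare.

Several ingredients have precedents. The offline $k$-server problem is well known to be a flow or assignment problem~\cite{CKPV91}. Raising the price of an overdemanded object is the basic step of auction algorithms~\cite{DGS86,Ber88}, and our monotonicity argument is of the kind used for chip-firing games~\cite{BLS91}. Prices on servers were used in~\cite{CEFJ15} to steer selfish requests, and priority classes were used as advice for matching in~\cite{DKR16,Cho26}. Unlike the bidders of an auction, our requests cannot revise their choices, so the prices must work in a single pass. Our $k$-server lower bound uses the nested sets of~\cite{KVV90,BKKK11}, and its counting step is close to the ``reserve law'' of~\cite{Cho26}.

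\section{Preliminaries}\label{sec:pre}

Logarithms are in base $2$ unless a base is shown. Throughout, $0<\eps\le1/4$.

\subsection{Online Advice Model.}

We use the \emph{online advice model} of~\cite{EFKR11}. With request $j$, a deterministic algorithm receives $b$ bits that may depend on the whole input. Its answer depends only on the first $j$ requests and their advice. The oracle is not computationally restricted. The algorithm does not know the length of the input.

We divide the requests into \emph{windows}. For $s\ge0$ and $N=2^s$, the window of length $N$ is $\{N,\dots,2N-1\}$. Part of our advice consists of one \emph{block} of bits per window.

\begin{fact}\label{fact:blocks}
Suppose that the block of each window of length $N$ has at most $BN$ bits, for an integer $B$. Then, with $2B$ bits per request, each block can be made available by the first request of its window.
\end{fact}

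\begin{proof}
Pad each block to $BN$ bits and send the blocks in order. Those of the windows of length at most $N$ have fewer than $2BN$ bits in total, and $2BN$ bits have been received with request $N$.
\end{proof}

\subsection{Competitive Analysis.}

For a minimization problem, an algorithm is $c$-competitive if $\ALG(\sigma)\le c\cdot\OPT(\sigma)+\alpha$ for every request sequence $\sigma$, where $\alpha$ does not depend on $\sigma$. For a maximization problem, the condition is $\ALG(\sigma)\ge\OPT(\sigma)/c-\alpha$.

\subsection{The $k$-Server Problem.}

There are $k$ servers at given points of a metric space with distance $d$. Each request $r_j$ is a point to which some server must be moved. The cost is the total distance moved. An algorithm is \emph{lazy} if it moves only the server that serves the current request. By the triangle inequality, every online or offline algorithm can be made lazy at no extra cost.

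\subsection{Scheduling and Matching.}

Each job must be assigned to one of $m$ machines when it arrives. On \emph{unrelated} machines, job $j$ has a processing time $p_{ij}\in(0,\infty]$ on machine $i$, finite for some $i$. On \emph{identical} machines, this time does not depend on $i$ and is called the size of the job. The load of a machine is the total processing time of its jobs. The objectives are to minimize the maximum load (makespan), to maximize the minimum load (machine covering), or to minimize the $\ell_p$ norm of the loads for a fixed $p>1$.

In \emph{bipartite matching}, each request is a vertex together with its offline neighbours. It is matched to a free neighbour or left unmatched, and the goal is a large matching.

\subsection{Prices for the Greedy Rule.}

Consider a finite sequence of \emph{items} and a finite, linearly ordered set $A$ of \emph{slots}. Each item $j$ has a set of \emph{admissible} slots and a cost $c(a,j)$ for each admissible slot $a$. For a vector of prices $y\in\mathbb Z^A$, the rule $\GR(y)$ processes the items in order. The \emph{height} of slot $a$ is $y_a$ plus the number of items placed on it so far. Item $j$ is placed on the admissible slot $a$ that minimizes $c(a,j)$ plus the height of $a$. Ties are broken by the order of $A$. The rule itself enforces no capacities.

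\begin{lemma}\label{lem:prices}
Let $\kappa\ge1$ be an integer. Suppose that some assignment $\varphi$ of the items to admissible slots places at most $\kappa$ items on each slot. Then there are integer prices $y\ge0$ such that $\GR(y)$ places at most $\kappa$ items on each slot, and exactly $\kappa$ items on each slot with $y_a>0$.
\end{lemma}

\begin{proof}
Compare the runs of $\GR$ before and after one price $y_a$ is raised by $1$. We claim that, after each item, the heights in the two runs agree except at one slot, which is higher by $1$ in the new run. Initially, that slot is $a$. Suppose it is $a'$ when the next item arrives. If the old run chooses a slot other than $a'$, then the new run chooses the same slot, since only $a'$ has become less attractive. If the old run chooses $a'$, then the exceptional slot becomes the one that the new run chooses. This proves the claim. Hence, raising $y_a$ lowers the number of items on $a$ by at most one, and does not lower the number of items on any other slot.

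Start with $y=0$. While some slot receives more than $\kappa$ items, raise its price by $1$. By the above, every slot with a positive price always receives at least $\kappa$ items. It remains to show that the procedure stops.

Suppose it does not, and let $S$ be the set of slots whose prices are raised infinitely often. Eventually, the prices outside $S$ are fixed, and the prices in $S$ are so large that an item is placed in $S$ only if all its admissible slots lie in $S$. Such an item is also assigned to $S$ by $\varphi$, so $S$ receives at most $\kappa|S|$ items. However, just before each further raise, every slot of $S$ receives at least $\kappa$ items and one of them receives more. This is a contradiction.
\end{proof}

\section{Online Algorithms with Advice for the $k$-Server Problem}\label{sec:server}

Let $x_0$ be the initial position of one of the servers, and let $\Delta$ be the sum of the initial distances of the servers from $x_0$. This section proves the following theorem.

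\begin{theorem}\label{thm:server}
For every $k$ and every metric space, there is a deterministic algorithm that uses $\log\frac1\eps+O(1)$ bits of advice per request and has cost at most $(1+\eps)\OPT+3\Delta$. The constant in $O(1)$ is absolute.
\end{theorem}

The algorithm first moves all servers to $x_0$. This costs $\Delta$, and starting from $x_0$ increases the optimal cost by at most $\Delta$. So we may assume that all servers start at $x_0$ and prove a bound of $(1+\eps)\OPT$. The oracle extends the input to the end of a window by repeating the last request, which does not change $\OPT$. Let $L=2^\lambda$ be the power of two with $6/\eps\le L<12/\eps$.

We first define a solution $\psi$ offline. We then show that a small amount of advice lets the algorithm reproduce it.

\subsection{A $(1+\eps)$-Approximate Solution.}

There are $k$ \emph{initial nodes}, located at $x_0$, and one node $j$ for each request, located at $r_j$. We write $d(a,a')$ for the distance between the locations of two nodes. A node \emph{precedes} request $j$ if it is initial or is one of $1,\dots,j-1$.

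A lazy solution defines an injective map that assigns to each request $j$ a node preceding it, namely the node from which its server departs. We say that $j$ \emph{takes} this node. Conversely, every such injective map is a solution: before request $j$, the servers stand on the $k$ nodes that precede $j$ and have not been taken. Fix an optimal map $\varphi$, and number the initial nodes so that $\varphi$ takes them in increasing order. Order all nodes by listing the initial nodes first and then $1,2,\dots$

Consider the window $W$ of length $N=2^s$. Let $F$ be the cost of $\varphi$ on $W$, and let $G$ be its cost on the requests $1,\dots,2N-1$. If $G>0$, the \emph{unit} $u$ of the window is the power of two (with integer exponent of either sign) such that
\begin{equation}\label{eq:unit}
u\le\frac{F+G/N}{LN}<2u .
\end{equation}
If $G=0$, all these requests are at $x_0$, and we set $u=1$.

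We apply Lemma~\ref{lem:prices} with $\kappa=1$. The items are the requests of $W$, and the slots are the $N$ nodes of $\varphi(W)$. A slot $a$ is admissible for $j$ if it precedes $j$, and its cost is
\[
c(a,j)=\lfloor d(a,j)/u\rfloor .
\]
Let $y$ be the resulting prices, and let $\psi(j)$ be the slot that $\GR(y)$ chooses for $j$. Then $\psi$ is a bijection from $W$ to $\varphi(W)$. The sets $\varphi(W)$ of different windows are disjoint. So $\psi$, defined in this way on every window, is a solution.

\begin{lemma}\label{lem:cost}
The cost of $\psi$ is at most $(1+\eps)\OPT$. Moreover, $\sum_{j\in W}c(\psi(j),j)\le3LN$ for the window $W$ of length $N$.
\end{lemma}

\begin{proof}
A window with $G=0$ contributes no cost, so assume $G>0$. Each slot is taken once, so its height never exceeds its price by more than $1$. Since $\varphi(j)$ is admissible for $j$,
\[
c(\psi(j),j)+y_{\psi(j)}\le c(\varphi(j),j)+y_{\varphi(j)}+1 .
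\]
Sum this over $j\in W$. The prices cancel because $\psi(W)=\varphi(W)$, and we get
\[
\sum_{j\in W}c(\psi(j),j)\le F/u+N .
\]
By~\eqref{eq:unit}, $F/u<2LN$, which gives the second claim.

As $d(a,j)<u\,(c(a,j)+1)$, the cost of $\psi$ on $W$ is at most $F+2uN\le F+\frac2L(F+G/N)$. Over all windows, the values $F$ sum to $\OPT$ and the values $G/N$ sum to at most $2\,\OPT$. The total is at most $(1+6/L)\OPT\le(1+\eps)\OPT$.
\end{proof}

The prices may be very large. The next lemma bounds their differences.

\begin{lemma}\label{lem:lipschitz}
Let $j\in W$. Let $a$ and $a'$ be slots of $W$ that precede $j$ and are not taken under $\psi$ by a request before $j$. Then $|y_a-y_{a'}|\le\lceil d(a,a')/u\rceil+1$.
\end{lemma}

\begin{proof}
Every slot is taken, so $a=\psi(j')$ for some $j'\ge j$ in $W$. The slot $a'$ is admissible for $j'$, and its height at that time is at most $y_{a'}+1$. Hence $c(a,j')+y_a\le c(a',j')+y_{a'}+1$. By the triangle inequality, $c(a',j')\le c(a,j')+\lceil d(a,a')/u\rceil$. This bounds $y_a-y_{a'}$, and the other direction is symmetric.
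\end{proof}

In particular, the prices of the initial nodes in $\varphi(W)$ differ by at most $1$. Subtracting the same integer from all prices of the window does not change $\GR(y)$. So we may assume that these initial nodes have price $0$ or $1$. Other prices may then be negative.

\subsection{The Online Algorithm.}

The \emph{class} of a request $j\in W$ is the least $i\ge0$ with $c(\psi(j),j)<2^iL$. The slot $\psi(j)$ is given the same class. A request of class $i\ge1$ has $c(\psi(j),j)\ge2^{i-1}L\ge iL$. So Lemma~\ref{lem:cost} implies the following.

\begin{fact}\label{fact:classes}
The classes of the requests of $W$ sum to at most $3N$, and so do the classes of its slots.
\end{fact}

Let $j$ have class $i$, and let $R=2^iL$. A \emph{candidate} for $j$ is a slot $a$ of $W$ that has class $i$, precedes $j$, has not yet been taken, and satisfies $c(a,j)<R$. The algorithm serves $j$ from the candidate that minimizes $c(a,j)+y_a$, breaking ties by the order of the nodes.

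\begin{lemma}\label{lem:decode}
If all earlier requests were served according to $\psi$, then this rule chooses $\psi(j)$. Its choice is determined by the costs $c(a,j)$ of the candidates and the residues of their prices modulo $8R=2^{i+3}L$.
\end{lemma}

\begin{proof}
The slot $\psi(j)$ is a candidate. It is the choice of $\GR(y)$ among all admissible slots, and the height of every candidate equals its price. So $\psi(j)$ is also the best candidate.

Every candidate is at distance less than $Ru$ from $r_j$. Two candidates are therefore at distance less than $2Ru$ from each other. By Lemma~\ref{lem:lipschitz}, their prices differ by at most $2R+1<4R$. This difference is determined by its residue modulo $8R$, and the rule depends on the prices only through their differences.
\end{proof}

To compute the costs, the algorithm needs the unit $u$, which cannot be written with few bits in an unbounded space. We describe it relative to a distance that the algorithm has seen. Let $D_j=\max_{t\le j}d(x_0,r_t)$. Let $j^*$ be the first request of $W$ with $2D_{j^*}\ge u$, if there is one, and let
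\[
g=1+\lfloor\log D_{j^*}\rfloor-\log u .
\]

\begin{lemma}\label{lem:unit}
For each $j\in W$ before $j^*$ (for each $j\in W$, if $j^*$ does not exist), all costs $c(a,j)$ are $0$. If $j^*$ exists, then $g$ is an integer with $0\le g\le\lambda+2s+1$.
\end{lemma}

\begin{proof}
If $a$ precedes $j$, then $d(a,j)\le2D_j$, which gives the first claim. Suppose that $j^*$ exists. From $u\le2D_{j^*}$ we get $g\ge0$. Every request is reached by a server that started at $x_0$, so $G\ge D_{j^*}>0$. By~\eqref{eq:unit}, $u>D_{j^*}/(2LN^2)$, and therefore $g<\lambda+2s+2$.
\end{proof}

So the algorithm does not need $u$ before request $j^*$, and from then on it can compute $u$ from $D_{j^*}$ and $g$.

\subsubsection{Formal Advice Definition.}

\paragraph{Blocks.} The block of the window $W$ of length $N$ contains the following.
\begin{enumerate}
\item The set $\varphi(W)$. It is a subset of the nodes $1,\dots,2N$ and the first $\min\{k,2N\}$ initial nodes, so $4N$ bits suffice.
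\item The classes of the requests and of the slots, in unary. By Fact~\ref{fact:classes}, this takes at most $8N$ bits.
\item For each slot $a$ of class $i$, the value $\lfloor y_a/L\rfloor\bmod2^{i+3}$. For each initial slot, also its price, which is one bit. By Fact~\ref{fact:classes}, this takes at most $7N$ bits.
\item The position of $j^*$ in $W$, or the fact that $j^*$ does not exist. This takes at most $N$ bits.
\item If $N\ge\lambda$ and $j^*$ exists, the number $g$ in unary. By Lemma~\ref{lem:unit}, this takes at most $3N$ bits.
\end{enumerate}
By Fact~\ref{fact:blocks}, the blocks are delivered in time with $46$ bits per request.

\paragraph{Advice per Request.} Each request carries one further field of $\lambda+O(1)$ bits.

For request $j+1$, with $j\ge1$, the field contains $y_j\bmod L$. Here $y_j$ is the price of node $j$ in the unique window in which it is a slot. If there is no such window, the field is unused. The value arrives in time, because node $j$ cannot be taken before request $j+1$.

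For request $1$, the field contains the numbers $g$ of all windows with $N<\lambda$. There are at most $1+\log\lambda$ such windows, and each number has $O(\log\lambda)$ bits. The total is $O(\log^2\lambda)$ bits, which is at most $\lambda+O(1)$.

\medskip
When request $j$ arrives, the algorithm knows the slots of its window, all their classes, the class of $j$, and the costs $c(a,j)$. So it knows the candidates. For each candidate $a$ of class $i$, it obtains $y_a\bmod2^{i+3}L$ from part~3 of the block and from $y_a\bmod L$. By Lemma~\ref{lem:decode} and induction, it follows $\psi$. It uses $\lambda+O(1)=\log\frac1\eps+O(1)$ bits per request. Together with Lemma~\ref{lem:cost}, this proves Theorem~\ref{thm:server}.

\section{Online Algorithms with Advice for Scheduling and Matching}\label{sec:sch}

For unrelated machines and for matching, there is no metric to control the prices. We control them instead by allowing a little extra capacity. The algorithm first produces a short list of options for each request, and the oracle then selects from the list.

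\subsection{General Framework.}

Suppose that each request $j$ reveals a finite set $\Gamma_j$ of \emph{options} from a linearly ordered universe. The oracle has an assignment $\varphi$ with $\varphi(j)\in\Gamma_j$. Let $n_v=|\varphi^{-1}(v)|$.

\begin{lemma}\label{lem:lists}
Let $K\ge2$ be an integer. With $O(\log K)$ bits of advice per request, an online algorithm can output for each request $j$ a list of $K$ options from $\Gamma_j$, with repetitions allowed, such that each option $v$ occurs at most $(K+1)n_v+1$ times in all lists together.
\end{lemma}

\begin{proof}
Replace request $j$ by $K$ \emph{tokens}, each of which chooses one entry of the list. If some option of $\Gamma_j$ has never been chosen, the token is \emph{fresh} and chooses the first such option. Otherwise, the token is \emph{old}. Old tokens choose no new option, so the fresh choices do not depend on the advice. Number the options in the order in which they are first chosen.

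Consider a window of length $N$. For each of its requests $j$ that has an old token, create one slot and attach it to the option $\varphi(j)$. This option has a number by the time of the first old token of $j$, and the number is at most $2KN$. Order the slots by these numbers. An old token of request $j$ may use, at cost $0$, any slot of the window that is attached to an option in $\Gamma_j$. It then chooses that option.

Placing the old tokens of each request on that request's own slot puts at most $K$ tokens on each slot. Apply Lemma~\ref{lem:prices} with $\kappa=K+1$, and place the old tokens by $\GR(y)$. An option $v$ is chosen by at most one fresh token. Over all windows, at most $n_v$ slots are attached to it, and each receives at most $K+1$ tokens. This gives the stated bound.

The block of the window lists the option number and the price of each slot. When an old token of $j$ is processed, all options of $\Gamma_j$ have been numbered, so the algorithm can identify the admissible slots and run $\GR(y)$.

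It remains to bound the size of the block. Let $q_h$ be the number of slots with price at least $h$. For $h\ge1$, these slots receive exactly $(K+1)q_h$ tokens. When such a token is placed, the slot of its own request has height at least $h$, and hence price at least $h-K-1$. Each request has at most $K$ old tokens, so
\[
(K+1)\,q_h\le K\,q_{h-K-1}.
\]
Thus $q_{i(K+1)}\le N\big(\frac K{K+1}\big)^i$ for $i\ge0$, and $\sum_ay_a=\sum_{h\ge1}q_h\le(K+1)^2N$. The prices, and the differences between consecutive option numbers, are therefore two sequences of at most $N$ non-negative integers with sum $O(K^2N)$. There are $2^{O(N\log K)}$ such pairs of sequences. Fact~\ref{fact:blocks} completes the proof.
\end{proof}

\subsection{Minimum Makespan on Unrelated Machines.}

We use the following rounding theorem~\cite{LST90,ST93}. Suppose that $x$ is a fractional assignment of the jobs in which machine $i$ has load $\ell_i$. Then there is an integral assignment that uses only pairs with $x_{ij}>0$ and gives machine $i$ a load of at most $\ell_i+\max\{p_{ij}:x_{ij}>0\}$.

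\begin{theorem}\label{thm:unrelated}
There is a deterministic algorithm for unrelated machines that uses $O(\log\frac1\eps)$ bits of advice per request and has makespan at most $(2+\eps)\OPT$.
\end{theorem}

\begin{proof}
Let $\delta=\eps/7$ and $\mu_j=\min_ip_{ij}$. Let $j^*$ be the first job with $\mu_j>\delta\,\OPT/j^2$. One bit per request marks $j^*$. Each earlier job is placed on its fastest machine, and these jobs have total processing time at most $2\delta\,\OPT$. In particular, $j^*$ exists.

Let $\tau=\mu_{j^*}(1+\delta)^g$, where $g$ is the least integer for which $\tau\ge\OPT$. Then $\tau<(1+\delta)\OPT$ and $0\le g\le1+\log_{1+\delta}((j^*)^2/\delta)$. So $g$ has $O(\log\frac1\delta+\log j^*)$ bits. It is sent with the first $j^*$ requests, using $O(\log\frac1\delta)$ bits of each.

We apply Lemma~\ref{lem:lists}, with $K=\lceil1/\delta^2\rceil$, to the jobs from $j^*$ on. For each machine $i$ with $p_{ij}\le\tau$, job $j$ has the option $(i,h)$, where $h\ge0$ is the integer with
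\[
\tau(1+\delta)^{-h-1}<p_{ij}\le\tau(1+\delta)^{-h}.
\]
The assignment $\varphi$ is given by an optimal schedule. Give each list entry weight $1/K$. This is a fractional assignment in which machine $i$ has load at most
\begin{align*}
\sum_{h\ge0}\frac{\tau}{(1+\delta)^{h}}\cdot\frac{(K+1)n_{(i,h)}+1}{K}
&\le\Big(1+\frac1K\Big)(1+\delta)\OPT+\frac{(1+\delta)\tau}{\delta K}\\
&\le(1+4\delta)\OPT .
\end{align*}
By the rounding theorem, one entry can be selected from each list so that all loads are at most $(1+4\delta)\OPT+\tau$. The lists do not depend on this selection. The oracle sends the position of the selected entry with $\lceil\log K\rceil$ further bits. Including the jobs before $j^*$, the makespan is at most $(2+7\delta)\OPT$.
\end{proof}

\subsection{Bipartite Matching.}

\begin{theorem}\label{thm:matching}
There is a deterministic algorithm that uses $O(\log\frac1\eps)$ bits of advice per request and finds a matching of size at least $(1-\eps)\OPT$.
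\end{theorem}

\begin{proof}
Fix a maximum matching $\varphi$. One bit tells the algorithm to skip the requests that $\varphi$ leaves unmatched. Apply Lemma~\ref{lem:lists} to the other requests, with their neighbours as options and $K=\lceil2/\eps\rceil$. Each offline vertex is listed at most $K+2$ times. Giving each entry weight $1/(K+2)$ yields a fractional matching of size $\frac K{K+2}\OPT\ge(1-\eps)\OPT$. The graph is bipartite, so the lists contain an integral matching that is at least as large. The oracle names the entry to use, if any.
\end{proof}

\subsection{Identical Machines.}

Here prices are not needed. The algorithms of~\cite{RRvS15} are told the final pattern of each machine. It suffices to tell the algorithm the rounded \emph{current} load of the machine that is to receive the job. The treatment of huge and small jobs below is adapted from~\cite{RRvS15}.

\begin{theorem}\label{thm:identical}
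For makespan, machine covering and the $\ell_p$ norm on identical machines, there are deterministic $(1+\eps)$-competitive algorithms that use $O(\log\frac1\eps)$ bits of advice per request.
\end{theorem}

\begin{proof}
Let $\delta$ be a small constant multiple of $\eps$. Let $U=\OPT$ for makespan and machine covering, and let $U$ be the average load for the $\ell_p$ norm. We may assume $U>0$. Let $S^*$ be an optimal schedule with the least sum of squared loads. Its least load is at most $U$. Removing any job from its machine leaves a load of at most $U$ on that machine. Otherwise, moving the job to a least loaded machine would reduce the sum of squares without worsening the objective. So every \emph{huge} job, one larger than $U$, is alone on its machine, and all other machines have load at most $2U$.

Call a job \emph{small} if its size is at most $\delta^2U$. Group the small jobs, in order of arrival, into \emph{bundles}, closing a bundle when its size reaches $\delta U$. Define a schedule $S$ from $S^*$ by replacing small jobs with bundles. A machine whose small jobs have total size $z$ receives between $\lfloor z/((1+\delta)\delta U)\rfloor$ and $\lceil z/(\delta U)\rceil$ bundles. This is possible because the number of bundles lies between the sums of these bounds. Each load changes by $O(\delta U)$.

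A \emph{piece} is a bundle or a job that is not small, and it arrives with its first job. A piece of size $z$ that is not huge has \emph{weight} $\lceil z/(\delta^3U)\rceil$. Each machine of $S$ without a huge job has total weight less than some integer $\omega=O(1/\delta^3)$ that depends only on $\delta$. Huge jobs have weight $\omega$.

The advice says whether a job is not small, starts a bundle, or continues the current bundle. For a new piece, it also gives the weight of the piece and the total weight $w$ of the earlier pieces on the same machine of $S$. The algorithm puts the piece on any machine of total weight $w$. By induction, it always has the same multiset of total weights as $S$, so such a machine exists. Huge jobs are again alone.

All pieces except possibly the last bundle have weight at least $1/\delta$. So, in either schedule, a machine without a huge job holds $O(1/\delta^2)$ pieces, and its load is within $O(\delta U)$ of $\delta^3U$ times its total weight. Hence, up to a permutation, the loads of the algorithm are within $O(\delta U)$ of those of $S^*$. This gives a ratio of $1+O(\delta)$ for makespan and machine covering. For the $\ell_p$ norm, the same follows from the triangle inequality and $\OPT\ge m^{1/p}U$.
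\end{proof}

\section{Lower Bounds}\label{sec:lb}

\subsection{The $k$-Server Problem.}

\begin{theorem}\label{thm:serverlb}
For $k=\lfloor1/(2\eps)\rfloor$, there is a metric space on which every deterministic $(1+\eps)$-competitive $k$-server algorithm needs at least $\log\frac1\eps-8$ bits of advice per request. This holds even if all the advice is given in advance.
\end{theorem}

\begin{proof}
An input consists of $R$ rounds of $k$ requests and is specified by permutations $\pi_1,\dots,\pi_R$ of $\{1,\dots,k\}$. Round $0$ consists of the $k$ distinct initial positions. Request $t$ of round $r\ge1$ is the formal point
\[
\big(\pi_1,\dots,\pi_{r-1};\ \pi_r(1),\dots,\pi_r(t-1)\big).
\]
This point determines the $k$ points of round $r-1$. It is at distance $1$ from the $i$-th of them for each $i\notin\{\pi_r(1),\dots,\pi_r(t-1)\}$. All other pairs of distinct points are at distance $2$. This defines a metric on the set of all such points. Serving request $t$ of round $r$ from point $\pi_r(t)$ of round $r-1$ shows that $\OPT\le kR$.

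Fix an advice string. This leaves a deterministic algorithm, which we may take to be lazy. Every request is at a new point and costs $1$ or $2$, and a point that has been vacated is never occupied again. Let $f_r$ be the number of moves of cost $2$ in round $r$.

We claim that, given $\pi_1,\dots,\pi_{r-1}$ and $f$, at most $2^{k(2f+1)}$ permutations $\pi=\pi_r$ lead to $f_r=f$. Identify the points of round $r-1$ with $1,\dots,k$, and let $S_t=\{\pi(t),\dots,\pi(k)\}$. A move of cost $1$ for request $t$ starts in $S_t$, and the $k-f$ moves of cost $1$ in the round start at distinct points. Let $V_t$ be the set of points of $S_t$ that hold no server just after request $t$ is served. It is determined by $\pi(1),\dots,\pi(t-1)$.

At least $k-t-f$ later requests of the round are served from $S_t\setminus V_t$, so $|V_t|\le f+1$. Call $t$ \emph{exceptional} if $\pi(t)\notin V_t$. In that case, $\pi(t)$ has not been vacated by step $t$ and is at distance $2$ from all later requests of the round. So no move of cost $1$ in this round starts at $\pi(t)$, and at most $f$ indices are exceptional.

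The permutation $\pi$ is determined by the set of exceptional indices, the values $\pi(t)$ at these indices, and the position of $\pi(t)$ in $V_t$ at the other indices. There are at most $2^kk^f(f+1)^k\le2^{k(2f+1)}$ possibilities, which proves the claim.

A $(1+\eps)$-competitive algorithm has $\sum_rf_r\le\eps kR+\alpha\le R$ for large $R$. There are at most $4^R$ vectors $(f_r)$ with this property. By the claim and $k\ge2$, one advice string serves at most $4^R2^{3kR}\le2^{4kR}$ inputs this well. There are $(k!)^R\ge(k/e)^{kR}$ inputs and $2^{bkR}$ advice strings. Hence $b\ge\log(k/e)-4\ge\log\frac1\eps-8$, using $k\ge1/(4\eps)$.
\end{proof}

Theorems~\ref{thm:server} and~\ref{thm:serverlb} prove Corollary~\ref{cor:main}.

\subsection{Scheduling.}

Part (b) of the next theorem is a quantitative variant of the lower bound for optimality in~\cite{RRvS15}.

\begin{theorem}\label{thm:schedlb}
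In the online advice model, the following hold for deterministic algorithms.
\begin{enumerate}
\item[(a)] A ratio below $2$ for makespan on $m$ unrelated machines needs at least $\log m$ bits per request.
\item[(b)] A ratio of $1+\eps$ on every number of identical machines needs $\Omega(\log\frac1\eps)$ bits per request, for makespan, machine covering and the $\ell_p$ norm.
\end{enumerate}
\end{theorem}

\begin{proof}
The processing times below can be scaled up arbitrarily, so we ignore the additive constant.

(a) The first job has processing time $1$ on every machine. If $2^b<m$, there is a machine $i$ on which no advice places this job. Then, for each machine other than $i$, a unit job arrives that can run only on that machine. The algorithm has makespan $2$, while $\OPT=1$.

(b) Let $Q=5m^2$. The first $2m$ jobs have sizes $m,2m,\dots,m^2$ and $1,2,\dots,m$. They are followed by jobs of sizes $Q-im-\pi(i)$ for $1\le i\le m$, where $\pi$ is a permutation. In an optimal schedule, all loads equal $Q$.

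Each of the last $m$ jobs is larger than $Q/2$. So the algorithm can reach equal loads only if its loads after $2m$ jobs are the numbers $im+\pi(i)$, in some order. These numbers determine $\pi$. If $2mb<\log m!$, the algorithm therefore fails to do so for some $\pi$. Loads are integers, so one load is then at least $Q+1$ and another is at most $Q-1$.

For makespan and machine covering, the ratio is at least $1+1/Q$. For the $\ell_p$ norm, convexity shows that the sum of the $p$-th powers of the loads is at least
\[
(m-2)Q^p+(Q+1)^p+(Q-1)^p=mQ^p+\Omega(Q^{p-2}).
\]
In all cases, the ratio is $1+\Omega(m^{-5})$, with a constant that depends only on $p$. A suitable $m=\Theta(\eps^{-1/5})$ gives $b\ge\frac12\log(m/e)=\Omega(\log\frac1\eps)$.
\end{proof}

\section{Comparison to the Semi-Online Advice Model}

In the model of~\cite{BKKKM09}, called semi-online in~\cite{RRvS15}, the algorithm reads advice from a tape at will, and one counts the total number of bits read on $n$ requests. All our upper bounds carry over. Theorem~\ref{thm:serverlb} also applies. So, in this model, a ratio of $1+\eps$ for the $k$-server problem needs and can be achieved with $n\log\frac1\eps\pm O(n)$ bits. For bipartite matching, Theorem~\ref{thm:matching} and the lower bound of~\cite{DKR16} give $\Theta(n\log\frac1\eps)$ bits. The proof of Theorem~\ref{thm:schedlb}, in contrast, uses the fact that the advice arrives gradually.

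Linear advice is essential for a $k$-server ratio that is independent of $k$. On finite metric spaces, $o(n)$ bits are no stronger than randomization~\cite{Mik16}, and so they cannot beat the $\Omega(\log^2k)$ bound of~\cite{BCR23}.

\section{Conclusions}

A constant number of advice bits per request brings the competitive ratio of the $k$-server problem arbitrarily close to $1$, and the excess over $1$ is $\Theta(2^{-b})$. Integer prices for a greedy rule also give the best possible limiting ratio for unrelated machines and the optimal order of advice for bipartite matching.

Theorem~\ref{thm:server} says nothing when $b$ is below an absolute constant, and we did not try to minimize this constant. We do not know whether the dependence on $\eps$ in Theorem~\ref{thm:unrelated} is necessary. It would also be interesting to know whether constant advice gives near-optimal solutions when each decision consumes several resources, as in hypergraph matching. There, the monotonicity behind Lemma~\ref{lem:prices} is lost.

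\begin{thebibliography}{AAFPW97}\small

\bibitem[AAFPW97]{AAFPW97} J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. \emph{J. ACM}, 44(3), 1997.

\bibitem[AH17]{AH17} S.~Albers and M.~Hellwig. Online makespan minimization with parallel schedules. \emph{Algorithmica}, 78(2), 2017.

\bibitem[ANR95]{ANR95} Y.~Azar, J.~Naor, and R.~Rom. The competitiveness of on-line assignments. \emph{J. Algorithms}, 18(2), 1995.

\bibitem[BCR23]{BCR23} S.~Bubeck, C.~Coester, and Y.~Rabani. The randomized $k$-server conjecture is false! In \emph{STOC}, 2023.

\bibitem[Ber88]{Ber88} D.~P. Bertsekas. The auction algorithm: a distributed relaxation method for the assignment problem. \emph{Ann. Oper. Res.}, 14, 1988.

\bibitem[BKKK11]{BKKK11} H.-J. B\"ockenhauer, D.~Komm, R.~Kr\'alovi\v{c}, and R.~Kr\'alovi\v{c}. On the advice complexity of the $k$-server problem. In \emph{ICALP}, 2011.

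\bibitem[BKKKM09]{BKKKM09} H.-J. B\"ockenhauer, D.~Komm, R.~Kr\'alovi\v{c}, R.~Kr\'alovi\v{c}, and T.~M\"omke. On the advice complexity of online problems. In \emph{ISAAC}, 2009.

\bibitem[BLS91]{BLS91} A.~Bj\"orner, L.~Lov\'asz, and P.~W. Shor. Chip-firing games on graphs. \emph{European J. Combin.}, 12(4), 1991.

\bibitem[CEFJ15]{CEFJ15} I.~R. Cohen, A.~Eden, A.~Fiat, and \L.~Je\.z. Pricing online decisions: beyond auctions. In \emph{SODA}, 2015.

\bibitem[Cho26]{Cho26} P.~Chowdhury. The advice complexity of online AdWords with hard budgets. arXiv:2611.35945, 2026.

\bibitem[CKPV91]{CKPV91} M.~Chrobak, H.~Karloff, T.~Payne, and S.~Vishwanathan. New results on server problems. \emph{SIAM J. Discrete Math.}, 4(2), 1991.

\bibitem[CKZ26]{CKZ26} C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.

\bibitem[DGS86]{DGS86} G.~Demange, D.~Gale, and M.~Sotomayor. Multi-item auctions. \emph{J. Political Economy}, 94(4), 1986.

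\bibitem[DKR16]{DKR16} C.~D\"urr, C.~Konrad, and M.~Renault. On the power of advice and randomization for online bipartite matching. In \emph{ESA}, 2016. arXiv:1602.07154.

\bibitem[Doh15]{Doh15} J.~Dohrau. Online makespan scheduling with sublinear advice. In \emph{SOFSEM}, 2015.

\bibitem[EFKR11]{EFKR11} Y.~Emek, P.~Fraigniaud, A.~Korman, and A.~Ros\'en. Online computation with advice. \emph{Theor. Comput. Sci.}, 412(24), 2011.

\bibitem[GKL13]{GKL13} S.~Gupta, S.~Kamali, and A.~L\'opez-Ortiz. On advice complexity of the $k$-server problem under sparse metrics. In \emph{SIROCCO}, 2013. arXiv:1305.2108.

\bibitem[KVV90]{KVV90} R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani. An optimal algorithm for on-line bipartite matching. In \emph{STOC}, 1990.

\bibitem[LLMV20]{LLMV20} S.~Lattanzi, T.~Lavastida, B.~Moseley, and S.~Vassilvitskii. Online scheduling via learned weights. In \emph{SODA}, 2020.

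\bibitem[LST90]{LST90} J.~K. Lenstra, D.~B. Shmoys, and \'E.~Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Math. Program.}, 46, 1990.

\bibitem[LX21]{LX21} S.~Li and J.~Xian. Online unrelated machine load balancing with predictions revisited. In \emph{ICML}, 2021.

\bibitem[Mik16]{Mik16} J.~W. Mikkelsen. Randomization can be as helpful as a glimpse of the future in online computation. In \emph{ICALP}, 2016. arXiv:1511.05886.

\bibitem[MMS90]{MMS90} M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator. Competitive algorithms for server problems. \emph{J. Algorithms}, 11(2), 1990.

\bibitem[OAI26]{OAI26} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, 2026.

\bibitem[RR15]{RR15} M.~P. Renault and A.~Ros\'en. On online algorithms with advice for the $k$-server problem. \emph{Theory Comput. Syst.}, 56(1), 2015.

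\bibitem[RRvS15]{RRvS15} M.~P. Renault, A.~Ros\'en, and R.~van Stee. Online algorithms with advice for bin packing and scheduling problems. \emph{Theor. Comput. Sci.}, 600, 2015. arXiv:1311.7589.

\bibitem[ST93]{ST93} D.~B. Shmoys and \'E.~Tardos. An approximation algorithm for the generalized assignment problem. \emph{Math. Program.}, 62, 1993.

\end{thebibliography}

\end{document}
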